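\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\newcommand{\one}{\mathbf 1}

\title{Growth gap, amenability and $\ell^p$-cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a non-amenable group acting properly and co-compactly on a geodesic space.
We make no curvature assumption, and only ask that the first $\ell^p$-cohomology of $G$ be non-zero for some finite $p$.
We prove that a subgroup of $G$ has full exponential growth rate if and only if it is co-amenable.
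We also characterize the existence of a growth gap for infinite index subgroups, and show that the action has purely exponential growth and is growth tight.
This applies to every word metric on a non-elementary hyperbolic or relatively hyperbolic group, and on a group with positive first $\ell^2$-Betti number.
The last class contains torsion groups and simple groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Kesten showed that amenability can be read off the spectral radius of a random walk \cite{Kes59}.
His criterion holds in every group.
Its counterpart for growth rates is much more fragile.
Let $G$ be a group acting properly by isometries on a metric space $X$ with base point $o$.
The \emph{exponential growth rate} of a subgroup $H$ is
\[
\omega_H=\limsup_{r\to\infty}\frac1r\ln\#\{h\in H : d(o,ho)\le r\}.
\]
The subgroup $H$ is \emph{co-amenable} if $H\backslash G$ carries a $G$-invariant mean.
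Grigorchuk \cite{Gri} and Cohen \cite{Coh} proved that a normal subgroup of a free group, with its standard metric, is co-amenable exactly when it has full growth rate.
This already fails for the product of two free groups of rank two with its standard generators: each factor has full growth rate.
The Amenability Problem asks for which actions the criterion is true.

\medskip
The known answers come from negative curvature.
After the work of Brooks \cite{Bro}, Roblin \cite{Rob} and Stadlbauer \cite{Sta}, the criterion was proved by Coulon, Dal'Bo and Sambusetti \cite{CDS} for all subgroups of a hyperbolic group acting on a Cayley graph, or co-compactly on a CAT($-1$) space.
Coulon, Dougall, Schapira and Tapie extended it to strongly positively recurrent actions on Gromov hyperbolic spaces \cite{CDST}.
For actions with a strongly contracting element, Coulon proved that a normal subgroup with amenable quotient has full growth rate \cite{Cou}.
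These proofs rest on a coding of the geodesic flow, on shadows, or on the Laplacian of a hyperbolic manifold.

\medskip
One of the stated aims of \cite{CDS} was to isolate the least amount of structure that the criterion needs.
We show that a single cohomology class is enough.

\begin{theo}[see Section~\ref{sec: proofs}]
\label{thm: main}
Let $G$ be a non-amenable group acting properly co-compactly by isometries on a proper geodesic space $X$.
Assume that $H^1(G,\ell^p(G))\neq0$ for some $p\in[1,\infty)$.
A subgroup $H$ of $G$ is co-amenable if and only if $\omega_H=\omega_G$.
\end{theo}

The hypothesis bears on $G$ alone.
Thus $X$ may be any Cayley graph of $G$, or the universal cover of any closed Riemannian manifold with fundamental group $G$.
The theorem applies to the following groups.
\begin{itemize}
\item Non-elementary hyperbolic and relatively hyperbolic groups.
They have a non-trivial Floyd boundary for an exponential scaling function \cite{Ger}, and a Lipschitz function separating two points of this boundary gives a non-zero class for $p$ large \cite{Pul}.
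In particular we recover both cases of \cite{CDS}.
\item Finitely generated groups with positive first $\ell^2$-Betti number.
This is the case $p=2$ \cite{BV}.
It covers all groups of deficiency at least two.
It also covers the residually finite torsion groups of L\"uck and Osin \cite{LO} and the simple groups of Osin and Thom \cite{OT}.
These are not acylindrically hyperbolic, and the former have no element of infinite order at all.
\end{itemize}

Our estimates are uniform in the subgroup.
Recall that $G$ has \emph{property} (FM) if each of its actions with an invariant mean has a finite orbit, see \cite{GM}.
Kazhdan's property (T) implies (FM).

\begin{theo}[see Section~\ref{sec: proofs}]
\label{thm: gap}
Let $G$ and $X$ be as in Theorem~\ref{thm: main}.
The supremum of $\omega_H$ over all infinite index subgroups $H$ is smaller than $\omega_G$ if and only if $G$ has property \textup{(FM)}.
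\end{theo}

For hyperbolic groups, the gap was derived from (T) in \cite{CDS} and from (FM) in \cite{CDST}, and the converse is due to Skenderi and Yehuda \cite{SY}.
Two other features of hyperbolic groups also follow from our hypothesis.

\begin{theo}[see Theorems~\ref{thm: pure} and \ref{thm: tight}]
\label{thm: counting}
Let $G$ and $X$ be as in Theorem~\ref{thm: main}.
\begin{enumerate}
\item The growth is purely exponential: there is $C$ such that for every $r\geq0$,
\[
C^{-1}e^{\omega_Gr}\le\#\{g\in G: d(o,go)\le r\}\le Ce^{\omega_Gr}.
\]
\item The action is growth tight: if $N$ is an infinite normal subgroup, then the growth rate of $G/N$ for the quotient metric is smaller than $\omega_G$.
\end{enumerate}
\end{theo}

For hyperbolic groups these statements are due to Coornaert \cite{Coo} and to Arzhantseva and Lysenok \cite{AL}.
Yang proved them for statistically convex-cocompact actions with a contracting element \cite{Yan}.
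Ding and Yang recently obtained growth tightness for word metrics on acylindrically hyperbolic groups \cite{DY}.
Note that our method says nothing about groups whose first $\ell^p$-cohomology vanishes for every $p$, such as higher rank lattices.

\bigskip
Here is the plan of the proof.
A non-zero class provides a function $v\colon G\to[0,1]$ with gradient in $\ell^p$ and no limit at infinity.
We call $y$ a \emph{mark} of $x\in G$ if $v(y)$ and $v(yx)$ differ by a definite amount.
Marks replace the points of a hyperbolic geodesic: they depend only on $x$, and not on a path leading to $x$.
A typical element of length $n$ has $O(n)$ marks.
On the other hand, for a suitable fixed $f$, the place where $f$ was inserted in a product $gfh$ is usually a mark.
This gives a differential inequality for the Poincar\'e series, and purely exponential growth follows (Section~\ref{sec: marks}).
Marks also force every short path that heads the same way as a typical geodesic to come close to it many times (Section~\ref{sec: bottlenecks}).

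\medskip
Suppose now that $H$ is not co-amenable but has full growth rate.
We follow an $H$-typical geodesic, insert a long random element at a prescribed scale, and continue at random.
Each scale produces a positive proportion of the group.
Hence two different scales must often produce the same element.
In that case the two paths meet between the two scales, so that the random element can be found inside an $H$-typical geodesic.
The spectral gap of $H\backslash G$ makes this unlikely (Section~\ref{sec: gap}).
The opposite implication is proved in Appendix~\ref{sec: roblin}.

\medskip
Some ingredients are borrowed.
Measuring the growth of $H$ with operators on $\ell^2(H\backslash G)$ comes from \cite{CDS,CDST}.
Gaining in a count by inserting a fixed word at a variable place goes back to Kesten's pattern theorem \cite{Kes63}, and is used in \cite{Yan,DY}.
The fact that a function of finite energy varies little along a well spread random path is classical in the potential theory of graphs \cite{LP}.

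\section{Preliminaries}

From now on $G$ and $X$ are as in Theorem~\ref{thm: main}.
We write $|g|=d(o,go)$ and $B(r)=\{g\in G:|g|\le r\}$.
We let $\omega=\omega_G$, which is positive since $G$ is not amenable.
The letters $C$ and $c$ denote positive constants which may change from line to line.
They depend only on the action and on the function $v$ chosen below, unless a subscript says otherwise.

\subsection{Discrete geodesics}

After rescaling the metric, every point of $X$ lies within $1/4$ of $Go$.
For $x\in G$ let $\ell(x)=\max\{1,\lfloor|x|\rfloor\}$ and fix a geodesic $\gamma$ from $o$ to $xo$.
Let $x_0=1$ and $x_{\ell(x)}=x$.
For $0<i<\ell(x)$, fix $x_i\in G$ with $d(x_io,\gamma(i))\le1/4$.
The elements $x_i$ with $i<\ell(x)$ are pairwise distinct, and
\begin{equation}
\label{eq: geod}
\bigl||x_i^{-1}x_j|-(j-i)\bigr|\le2,\qquad 0\le i\le j\le\ell(x).
\end{equation}
In particular the steps $x_i^{-1}x_{i+1}$ belong to the finite symmetric set $S=B(3)$, which therefore generates $G$.
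Cutting this path at $m$ places writes $x=z_0\cdots z_m$, with
\begin{equation}
\label{eq: cut}
|z_0|+\dots+|z_m|\le|x|+2m+3.
\end{equation}
Since $B(r+r')\subset B(r+1)B(r'+1)$, the map $r\mapsto\#B(r+2)$ is submultiplicative.
Hence
\begin{equation}
\label{eq: lower}
\#B(r)\geq e^{\omega(r-2)}.
\end{equation}

\paragraph{Measures.}
Let $E_s(g)=e^{-s|g|}$ and $Z(s)=\sum_gE_s(g)$.
For a real number $n\geq1$ we set
\[
\mu_n=E_s/Z(s),\qquad\text{where }s=\omega+1/n.
\]
We write $\sigma_r$ for the uniform probability measure on $B(r)$.
All these measures are symmetric.

\subsection{Averaging operators}

Let $Y$ be a non-empty set on which $G$ acts on the right.
Let $\pi$ be the representation on $\ell^2(Y)$ given by $[\pi(g)\xi](y)=\xi(yg)$.
For $\phi\colon G\to\R_+$ we let $\pi(\phi)=\sum_g\phi(g)\pi(g)$.
Its norm, possibly infinite, is a monotone function of $\phi$ and can be computed on non-negative vectors.
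By the criteria of Kesten and Hulanicki--Reiter \cite[Appendix~G]{BHV}, $Y$ has an invariant mean if and only if $\|\pi(\sigma_3)\|=1$.
In this case $\|\pi(\kappa)\|=1$ for every finitely supported probability measure $\kappa$.

\begin{lemm}
\label{res: renewal}
Let $s\in(\omega,\omega+1]$ and $\Lambda=\|\pi(E_s)\|$.
Then $\|\pi(E_{s-c/\Lambda})\|\le C\Lambda$.
In particular $Z(s)\geq c/(s-\omega)$.
\end{lemm}

\begin{proof}
Note that $1\le\Lambda\le Z(s)$.
Let $t=1/(2\Lambda)$ and $x\in G$.
Distinct subsets of $\{1,\dots,\ell(x)-1\}$ cut $x$ into distinct tuples.
By \eqref{eq: cut},
\[
\sum_{k\geq1}t^kE_s^{*k}(x)\geq te^{-3s}\left(1+te^{-2s}\right)^{\ell(x)-1}e^{-s|x|}\geq ct\,e^{-(s-ct)|x|}.
\]
The left hand side defines an operator of norm at most $1$, whence the first claim.
If $Y$ is a point, it says that $Z$ is finite at $s-c/Z(s)$, so this number is at least $\omega$.
\end{proof}

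\subsection{Cohomology and marks}

For $v\colon G\to\R$ let $|\nabla v|(g)=\max_{z\in S}|v(gz)-v(g)|$.
The space $H^1(G,\ell^p(G))$ is the quotient of $\{v:|\nabla v|\in\ell^p\}$ by $\ell^p+\R$.

\begin{lemm}
\label{res: function}
There are an integer $p\geq2$ and a map $v\colon G\to[0,1]$ such that $|\nabla v|\in\ell^p$ and both $v^{-1}(0)$ and $v^{-1}(1)$ are infinite.
\end{lemm}

\begin{proof}
Let $v$ represent a non-zero class.
As $G$ is not amenable, $\|\phi\|_p\le C\|\,|\nabla\phi|\,\|_p$ for every finitely supported $\phi$.
If $v$ had a finite limit $a$ at infinity, we could apply this to $(v-a-\epsilon)_+$ and $(a-\epsilon-v)_+$ and get $v-a\in\ell^p$.
If $v$ tended to $\pm\infty$, the functions $(t\mp v)_+$ would be bounded in $\ell^p$ as $t\to\infty$, which is absurd.
So $\liminf v<\limsup v$ at infinity.
It remains to normalize $v$, truncate it, and increase $p$.
\end{proof}

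We fix $v$ and $p$ once and for all, and write $w=|\nabla v|$.
For all $x,y\in G$,
\begin{equation}
\label{eq: variation}
|v(yx)-v(y)|\le\sum_{i<\ell(x)}w(yx_i).
\end{equation}

\begin{defi}
Let $\tau>0$.
The set of \emph{$\tau$-marks} of $x\in G$ is
\[
M_\tau(x)=\{y\in G:|v(yx)-v(y)|\geq\tau\}.
\]
\end{defi}

The triangle inequality and \eqref{eq: variation} give
\begin{equation}
\label{eq: marks}
M_{\tau+\tau'}(xx')\subset M_\tau(x)\cup M_{\tau'}(x')x^{-1}
\qquad\text{and}\qquad
\#M_\tau(x)\le C_\tau\,\ell(x)^p.
\end{equation}

\section{Marks and orbit counting}
\label{sec: marks}

\subsection{Variation along a random geodesic}

A family $\mathcal M$ of symmetric probability measures on $G$ is \emph{spread} if a random element $x$ with law in $\mathcal M$ satisfies
\[
\P\bigl(i<\ell(x)\text{ and }x_i=z\bigr)\le Ce^{-\omega i},\qquad\forall i\in\N,\ \forall z\in G,
\]
with the same constant for the whole family.
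By \eqref{eq: geod} and \eqref{eq: cut}, the family $(\mu_n)$ is spread.
In the next two lemmas $\mathcal M$ is a spread family.

\begin{lemm}
\label{res: tail}
Let $x$ be a random element with law in $\mathcal M$.
\begin{enumerate}
\item For all $y\in G$ and $k\in\N$, we have $\E\sum_{k\le i<\ell(x)}w(yx_i)\le Ce^{-\omega k/p}$.
\item There is a map $\varepsilon\colon G\to[0,1]$, which depends only on $\mathcal M$ and tends to $0$ at infinity, such that $\E|v(yx)-v(y)|\le\varepsilon(y)$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Jensen's inequality the $i$-th term has expectation at most $(Ce^{-\omega i})^{1/p}\|w\|_p$.
This proves the first point.
For fixed $k$, the first $k$ terms in \eqref{eq: variation} add up to at most $k\max_{z\in B(k+2)}w(yz)$, which tends to $0$ as $y\to\infty$.
The second point follows.
\end{proof}

\begin{lemm}
\label{res: junction}
Let $\epsilon>0$ and let $F\subset G$ be finite.
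There are $f_-,f_+\in G$ such that for all $f\in F$ and all random elements $g$, $h$ with laws in $\mathcal M$,
\[
\P\bigl(v(f_-g^{-1})>1/8\bigr)\le\epsilon
\qquad\text{and}\qquad
\P\bigl(v(f_+fh)<7/8\bigr)\le\epsilon.
\]
Outside these two events, $f_-g^{-1}$ is a $1/2$-mark of $gf_-^{-1}f_+fh$.
\end{lemm}

\begin{proof}
Take $f_-\in v^{-1}(0)$ and $f_+\in v^{-1}(1)$ far enough.
Then $v(f_+f)$ is close to $1$ for every $f\in F$, and we apply Lemma~\ref{res: tail}.
The last assertion is immediate from the definition of marks.
\end{proof}

The next estimate is where the polynomial bound in \eqref{eq: marks} becomes linear.
Let $q=p+2$.
For $\phi\colon G\to\R_+$ in $\ell^p$ and $k\in\{1,2,\dots,\infty\}$ we let
\[
\Sigma_{\phi,k}(x,y)=\sum_{i<\min\{k,\ell(x)\}}\phi(yx_i).
\]

\begin{lemm}
\label{res: moment}
Let $x$ have law $\mu_n$ and let $s=\omega+1/n$.
Set $L_k=\E\min\{k,\ell(x)\}$ and $Z_k=\sum_{|g|\le k+2}e^{-s|g|}$.
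Then
\[
\E\sum_{y\in G}\Sigma_{\phi,k}(x,y)^q\le C\|\phi\|_p^q\,L_k^{1-1/p}Z_k^{1/p}.
\]
\end{lemm}

\begin{proof}
Let $\Theta(z)=\sup_y\phi(y)\phi(yz)$.
Since $\Theta(z)^p\le\sum_y\phi(y)^p\phi(yz)^p$, we have $\|\Theta\|_p\le\|\phi\|_p^2$.
Expand the $q$-th power and order the indices $i_1\le\dots\le i_q$.
The product of the two extreme factors is at most $\Theta(x_{i_1}^{-1}x_{i_q})$.
By H\"older's inequality, the product of the $p$ other factors has sum over $y$ at most $\|\phi\|_p^p$.
Hence the expectation is bounded by
\[
q!\,\|\phi\|_p^p\sum_{j\geq0}(j+1)^p\sum_{z\in G}m_j(z)\Theta(z),
\]
where $m_j(z)$ is the expected number of indices $i$ such that $i+j<\min\{k,\ell(x)\}$ and $x_i^{-1}x_{i+j}=z$.
The total mass of $m_j$ is at most $L_k$.
Given $z$, the pair $(x,i)$ is determined by $x_i\in B(k+2)$ and $x_{i+j}^{-1}x$.
So \eqref{eq: geod} and \eqref{eq: cut} give $m_j(z)\le CZ_ke^{-\omega j}$.
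Applying H\"older's inequality again,
\[
\sum_zm_j(z)\Theta(z)\le L_k^{1-1/p}\left(CZ_ke^{-\omega j}\right)^{1/p}\|\phi\|_p^2.
\]
We conclude by summing over $j$.
\end{proof}

\subsection{Purely exponential growth}

\begin{theo}
\label{thm: pure}
For all $n\geq1$ and $r\geq0$ we have
\[
cn\le Z(\omega+1/n)\le Cn
\qquad\text{and}\qquad
ce^{\omega r}\le\#B(r)\le Ce^{\omega r}.
\]
\end{theo}

\begin{proof}
The lower bounds are Lemma~\ref{res: renewal} and \eqref{eq: lower}.
Apply Lemma~\ref{res: junction} with $F=\{1\}$ and $\epsilon=1/2$.
Let $s=\omega+1/n$, and consider the pairs $(g,h)$ that avoid the two events of that lemma.
Their total $E_s\otimes E_s$-weight is at least $Z(s)^2/4$.
Such a pair is determined by $x=gf_-^{-1}f_+h$ and the mark $f_-g^{-1}\in M_{1/2}(x)$.
Its weight is at most $CE_s(x)$.
Using \eqref{eq: variation} and Lemma~\ref{res: moment} with $\phi=w$ and $k=\infty$, we get
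\[
Z(s)^2\le C\sum_{x\in G}\#M_{1/2}(x)\,E_s(x)\le CZ(s)\,L_\infty^{1-1/p}Z(s)^{1/p}.
\]
Thus $Z(s)\le CL_\infty$.
The mean length $-Z'(s)/Z(s)$ decreases with $s$, so it is bounded away from zero on $(\omega,\omega+1]$.
Hence $L_\infty\le-CZ'(s)/Z(s)$.
It follows that $(1/Z)'\geq c$ on this interval, and $Z(s)\le C/(s-\omega)$.

\medskip
Taking $s=\omega+1/r$ we obtain
\begin{equation}
\label{eq: average}
\sum_{g\in B(r)}e^{-\omega|g|}\le Cr,\qquad\forall r\geq1.
\end{equation}
Let $a_k=e^{-\omega k}\#\{g:||g|-k|\le2\}$.
By \eqref{eq: average}, for every $m\geq1$ there is $k\le m$ with $a_k+a_{m-k}\le C$.
By \eqref{eq: geod}, at most $a_ka_{m-k}e^{\omega m}$ elements $x$ satisfy $\ell(x)=m$.
Summing over $m\le r+1$ gives the upper bound on $\#B(r)$.
\end{proof}

We record a few consequences.
If $x$ has law $\mu_n$, then $\E\,\ell(x)\le Cn$ and $\P(|x|\le r)\le Cr/n$ for $r\geq1$.
Lemma~\ref{res: moment} becomes
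\begin{equation}
\label{eq: moment}
\E\sum_{y\in G}\Sigma_{\phi,k}(x,y)^q\le C\|\phi\|_p^q\min\{k,n\}.
\end{equation}
Moreover the family $(\sigma_r)$ is spread, since $\#B(r-i+3)\le Ce^{-\omega i}\#B(r)$.
From now on $\mathcal M$ consists of all the $\mu_n$ and all the $\sigma_r$.

\subsection{The number of marks}

\begin{lemm}
\label{res: few}
If $x$ has law $\mu_n$ and $r\geq1$, then
\[
\E\,\#M_\tau(x)\le C_\tau n
\qquad\text{and}\qquad
\E\,\#\bigl(M_\tau(x)\cap B(r)\bigr)\le C_\tau r.
\]
\end{lemm}

\begin{proof}
The first bound follows from \eqref{eq: variation} and \eqref{eq: moment}.
For the second one let $k=\lceil pr\rceil$.
If $y$ is a $\tau$-mark, then either $\Sigma_{w,k}(x,y)\geq\tau/2$, or the terms with $i\geq k$ in \eqref{eq: variation} add up to at least $\tau/2$.
On average there are at most $C_\tau r$ marks of the first kind, by \eqref{eq: moment}.
By Lemma~\ref{res: tail}, on average at most $C_\tau\#B(r)e^{-\omega r}\le C_\tau$ marks of the second kind lie in $B(r)$.
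\end{proof}

\begin{lemm}
\label{res: many}
For every $\epsilon>0$ there is $\delta>0$ such that for all sufficiently large $n$, the set $\mathcal E=\{x:\#M_{1/6}(x)\le\delta n\}$ satisfies $\mu_n(\mathcal E)\le\epsilon$.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{res: junction} with $F=\{1\}$ and $\epsilon/2$, and let $f=f_-^{-1}f_+$.
Suppose that $\mu_n(\mathcal E)>\epsilon$.
The pairs $(g,h)\in\mathcal E^2$ avoiding the two events of that lemma have $\mu_n\otimes\mu_n$-mass at least $\epsilon^2/4$.
Such a pair is determined by $x=gfh$ and a $1/2$-mark of $x$.
By \eqref{eq: marks}, this element $x$ has at most $2\delta n+C_\epsilon$ such marks.
Moreover $\mu_n(g)\mu_n(h)\le C_\epsilon\mu_n(x)/n$.
Hence $\epsilon^2/4\le C_\epsilon(2\delta+C_\epsilon/n)$.
This is impossible if $\delta$ is small and $n$ is large.
\end{proof}

\section{Bottlenecks}
\label{sec: bottlenecks}

We now prove a substitute for the Morse lemma.
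It concerns paths whose endpoint cannot be told apart from $h$ by the translates of $v$ at a given scale.

\begin{defi}
Let $h\in G$, $k\in\N$ and $r\geq0$.
A \emph{$(k,r)$-approach} to $h$ is a sequence $z_0,\dots,z_m$ in $G$, where $m=5pk$, such that
\begin{enumerate}
\item $z_0\in B(r)$, the steps $z_t^{-1}z_{t+1}$ belong to $S$, and $z_0,\dots,z_{m-1}$ are distinct;
\item $|v(yz_m)-v(yh)|\le1/48$ for every $y\in B(3k)$.
\end{enumerate}
Given $R\geq1$, the element $h$ is a \emph{$(k,r)$-bottleneck} if $\ell(h)>2k$ and, for every such approach, at least $k/R$ indices $t<m$ satisfy $z_t\in\bigcup_{i<2k}h_iB(R)$.
\end{defi}

\begin{prop}
\label{res: bottleneck}
One can choose $R$ so that the following holds.
For every $r\geq0$, every sufficiently large $k$ (depending on $r$) and every $n\geq Rk$, the $(k,r)$-bottlenecks have $\mu_n$-measure at least $1/2$.
\end{prop}

It is essential that $R$ does not depend on $r$.

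\begin{proof}
Let $h$ have law $\mu_n$.
We exclude five events, each of probability at most $1/10$.
The first one is $\ell(h)\le2k$, which is that unlikely as soon as $n/k$ is large.
Outside this event, pick $j$ uniformly in $\{k+1,\dots,2k\}$ and write $h=uh'$ with $u=h_j$.
By \eqref{eq: cut} and Theorem~\ref{thm: pure}, the law of $(u,h')$ is dominated by $C\mu_k\otimes\mu_n$.
By Lemma~\ref{res: many} there is a constant $\delta>0$ such that, for $k$ large, we can exclude the event $\#M_{1/6}(u)\le\delta k$.

\paragraph{Selecting marks.}
Let $D_1$ be the set of $y\in M_{1/6}(u)$ such that $|v(yuh')-v(yu)|\geq1/12$.
By Lemma~\ref{res: tail},
\[
\E\,\#D_1\le C\sum_{u\in G}\mu_k(u)\sum_{y\in M_{1/6}(u)}\varepsilon(yu).
\]
As $\varepsilon$ tends to $0$ at infinity, Lemma~\ref{res: few} shows that this is $o(k)$, uniformly in $n$.
So for $k$ large we can exclude the event $\#D_1\geq\delta k/4$.

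Let $D_2$ be the set of $y\in M_{1/6}(u)$ such that $|yh_i|>R_0$ for all $i<2k$.
Such an element satisfies $\Sigma_{\phi,2k}(h,y)\geq1/6$, where $\phi$ is the restriction of $w$ to the complement of $B(R_0)$.
By \eqref{eq: moment}, $\E\,\#D_2\le Ck\|\phi\|_p^q$.
We fix $R_0$ large enough to exclude the event $\#D_2\geq\delta k/4$.

The set $W=M_{1/6}(u)\setminus(D_1\cup D_2)$ has at least $\delta k/2$ elements.
It is contained in $M_{1/12}(h)$ and in $\bigcup_{i<2k}B(R_0)h_i^{-1}$, hence in $B(3k)$ if $k$ is large.

\paragraph{The total gradient.}
Let $\tilde w(z)=\sum_{a\in B(R_0)}w(az)$, which belongs to $\ell^p$.
For every $z\in G$,
\[
\sum_{y\in W}w(yz)\le\sum_{i<2k}\tilde w(h_i^{-1}z)=\Psi_1(z)+\Psi_2(z),
\]
where $\Psi_1$ collects the terms with $|h_i^{-1}z|\le R_1$ and $\Psi_2$ the other ones.
Since the $h_i$ are distinct, $\Psi_1$ is bounded by a constant $C_{R_1}$.
It vanishes outside $\bigcup_{i<2k}h_iB(R_1)$.
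On the other hand $\Psi_2(z)=\Sigma_{\phi',2k}(h,z^{-1})$, where $\phi'$ is the restriction of $g\mapsto\tilde w(g^{-1})$ to the complement of $B(R_1)$.
By \eqref{eq: moment} we can exclude a fifth event and assume that $\|\Psi_2\|_q\le Ck^{1/q}\|\phi'\|_p$.
Fix $R_1$ large enough.
Then, by H\"older's inequality, the sum of $\Psi_2$ over any set of $5pk$ points is at most $\delta k/200$.

\paragraph{Conclusion.}
Let $(z_t)$ be a $(k,r)$-approach to $h$.
The cardinality of $M_{1/48}(z_0)$ is bounded in terms of $r$.
So for $k$ large, at least $\delta k/4$ elements $y\in W$ lie outside this set.
Each of them satisfies
\[
\sum_{t<m}w(yz_t)\geq|v(yz_m)-v(yz_0)|\geq\frac1{12}-\frac1{48}-\frac1{48}=\frac1{24}.
\]
Summing over $y$ gives $\sum_{t<m}\Psi_1(z_t)\geq\delta k/96-\delta k/200$.
Hence at least $\delta k/(200\,C_{R_1})$ of the points $z_t$ lie in $\bigcup_{i<2k}h_iB(R_1)$.
The constants $\delta$, $R_0$ and $R_1$ do not depend on $r$, so any sufficiently large $R$ works.
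\end{proof}

We fix this constant $R$ for the rest of the paper.

\section{From spectral gap to growth gap}
\label{sec: gap}

This section is devoted to the following statement and its consequences.

\begin{theo}
\label{thm: spectral}
For every $\epsilon>0$ there are $\eta>0$ and $D>0$ with the following property.
If $G$ acts on a set $Y$ and $\|\pi(\sigma_3)\|\le1-\epsilon$, then $\|\pi(\sigma_r)\|\le De^{-\eta r}$ for every $r\geq0$.
\end{theo}

In view of Lemma~\ref{res: renewal}, it is enough to gain a large constant factor at one scale.

\begin{prop}
\label{res: one scale}
For every $\theta\in(0,1)$ there is $\rho>0$ with the following property.
For every finitely supported probability measure $\nu_0$ on $G$, there is $n_*$ such that, whenever $\|\pi(\nu_0)\|\le\rho$, some $n\in[1,n_*]$ satisfies $\|\pi(\mu_n)\|\le\theta$.
\end{prop}

\subsection{The data}

Let $\epsilon=\theta/24$.
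Apply Lemma~\ref{res: junction} with $F$ the support of $\nu_0$, and let $\nu$ be the left translate of $\nu_0$ by $f_-^{-1}f_+$.
Note that $\|\pi(\nu)\|=\|\pi(\nu_0)\|$.
Let $L$ bound $|f_-|$ and the lengths of the elements in the support of $\nu$.

\paragraph{Good triples.}
Let $A\geq1$, let $J$ be an integer, and let
\[
n_1\le k_1\le n_2\le k_2\le\dots\le n_J\le k_J\le n_\infty
\]
be integers such that $An_1\geq2L$ and $k_j\geq r_j$, where $r_j=An_j+L$.
A triple $(g,f,h)$, with $f$ in the support of $\nu$, is \emph{$j$-good} if the following holds.
\begin{enumerate}
\item[(G1)] $f_-g^{-1}\in M_{1/2}(gfh)$.
\item[(G2)] $|g|\le An_j$, \ $\#M_{1/6}(g)\le An_j$ \ and \ $\#\bigl(M_{1/6}(h)\cap B(3An_j)\bigr)\le A^2n_j$.
\item[(G3)] $h$ is a $(k_j,r_j)$-bottleneck.
\item[(G4)] For every $i<j$, we have $\ell(g)>5pk_i$ and
\[
|v(yg_{5pk_i})-v(ygfh)|\le1/48,\qquad\forall y\in B(4k_i).
\]
\end{enumerate}

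\begin{lemm}
\label{res: scales}
There is $A$, depending only on $\theta$, such that for every $J$ the scales can be chosen as follows.
For every $j\le J$, under $\mu_{n_j}\otimes\nu\otimes\mu_{n_\infty}$, condition \textup{(G3)} has probability at least $1/2$, and the three other conditions hold together with probability at least $1-6\epsilon$.
\end{lemm}

\begin{proof}
By Lemma~\ref{res: junction}, (G1) fails with probability at most $2\epsilon$.
By Lemma~\ref{res: few} and Markov's inequality, each part of (G2) fails with probability at most $C/A$.
We fix $A$ so that $C/A\le\epsilon$.

We choose the scales from left to right.
Given $n_i$, take $k_i$ large enough for Proposition~\ref{res: bottleneck} with $r=r_i$.
By Lemma~\ref{res: tail}, whatever $n_j$ is, the probability that $\ell(g)>5pk_i$ and $|v(yg_{5pk_i})-v(yg)|>1/144$ for some $y\in B(4k_i)$ is at most $Ce^{4\omega k_i}e^{-5\omega k_i}$.
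We take $k_i$ large enough to make this less than $\epsilon/(2J)$.

Suppose now that $k_{j-1}$ is chosen and let $n_j\to\infty$.
Then $g$ tends to infinity in probability.
So for each fixed $y$, both $v(ygf)-v(yg)$ and $v(ygfh)-v(ygf)$ tend to $0$ in probability, uniformly in $n_\infty$ (Lemma~\ref{res: tail}).
Hence (G4) fails with probability at most $\epsilon$ if $n_j$ is large.
Finally we take $n_\infty\geq Rk_J$.
\end{proof}

None of these choices involves $Y$.
Assume from now on that $\|\pi(\mu_{n_j})\|>\theta$ for every $j\le J$.
There are non-negative unit vectors $\xi_j,\xi_j'$ such that
\[
\varphi_j(g)=\langle\pi(g)\xi_j,\xi_j'\rangle\in[0,1]
\]
has $\mu_{n_j}$-average at least $\theta$.
We define a measure on $G$ by
\[
\chi_j(x)=\sum\varphi_j(g)\,\mu_{n_j}(g)\,\nu(f)\,\mu_{n_\infty}(h),
\]
where the sum runs over the $j$-good triples with $gfh=x$.
Since (G3) involves only $h$, the mass of $\chi_j$ is at least $\theta/2-6\epsilon=\theta/4$.

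\subsection{Collisions}

Let $s=\omega+1/n_\infty$ and $s_j=\omega+1/n_j$, so that $s\le s_j$.
We estimate
\[
I_{ij}=\sum_{x\in G}\frac{\chi_i(x)\chi_j(x)}{\mu_{n_\infty}(x)}.
\]

\begin{lemm}
\label{res: diagonal}
There is $C_0$, which depends on $\theta$ and $\nu$ but not on $J$ or on the scales, such that $I_{jj}\le C_0$.
\end{lemm}

\begin{proof}
Let $x$ be the product of a $j$-good triple $(g,f,h)$, and let $y\in M_{1/2}(x)\cap B(r_j)$.
By \eqref{eq: marks}, either $y\in M_{1/6}(g)$, or $yg\in M_{1/6}(f)$, or $ygf\in M_{1/6}(h)$.
Moreover $|ygf|\le3An_j$.
So by (G2) there are at most $C_{\theta,\nu}\,n_j$ such marks $y$.
By (G1), any $j$-good triple with product $x$ is determined by its middle term and one of these marks.
By Theorem~\ref{thm: pure}, any such triple satisfies
\[
\mu_{n_j}(g)\mu_{n_\infty}(h)\le\frac C{n_j}e^{-s|g|}\mu_{n_\infty}(h)\le\frac{Ce^{sL}}{n_j}\mu_{n_\infty}(x).
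\]
Thus $\chi_j\le C_0\mu_{n_\infty}$.
As $\chi_j$ has mass at most $1$, the lemma follows.
\end{proof}

\begin{lemm}
\label{res: off diagonal}
There is $C_1$, independent of $\theta$, $\nu$, $J$ and the scales, such that $I_{ij}\le C_1\|\pi(\nu)\|$ for all $i<j$.
\end{lemm}

\begin{proof}
Let $(g,f,h)$ be $i$-good and $(g',f',h')$ be $j$-good, with the same product $x$.
We have $|gf|\le r_i\le k_i$.
By (G4) applied to the second triple, the points $z_t=(gf)^{-1}g'_t$, for $0\le t\le5pk_i$, form a $(k_i,r_i)$-approach to $h=(gf)^{-1}x$.
By (G3) applied to the first triple, at least $k_i/R$ indices $t$ satisfy
\[
g'_t=gfaz,\qquad\text{with }z\in B(R)\text{ and }a\in\{h_0,\dots,h_{2k_i-1}\}.
\]
For each of them let $b=(g'_t)^{-1}g'$, so that $g'=gfazb$.
Since $x=g'_tz^{-1}(a^{-1}h)$, the triangle inequality and \eqref{eq: cut} give
\[
|x|\le|g'_t|+R+|a^{-1}h|,\qquad|g'|\geq|g'_t|+|b|-5,\qquad|h|\geq|a|+|a^{-1}h|-5.
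\]
Using $\omega\le s\le s_j$, we deduce that
\[
\frac{\mu_{n_j}(g')\,\mu_{n_\infty}(h)}{\mu_{n_\infty}(x)}\le C\,e^{-\omega|a|}\,\mu_{n_j}(b).
\]
The point is that this constant does not involve $f$ or $f'$.

The tuple $(g,f,a,z,b,f',h')$ determines both triples, and distinct indices $t$ give distinct elements $b$.
Bounding $\varphi_i$ by $1$, we get
\[
I_{ij}\le\frac{CR}{k_i}\sum_{g,a,z,b,f',h'}\mu_{n_i}(g)\,e^{-\omega|a|}\,\mu_{n_j}(b)\,\nu(f')\,\mu_{n_\infty}(h')\sum_{f\in G}\nu(f)\,\varphi_j(gfazb),
\]
where the only remaining constraints are $a\in B(2k_i+2)$ and $z\in B(R)$.
The inner sum is a coefficient of $\pi(\nu)$ between two unit vectors, so it is at most $\|\pi(\nu)\|$.
By \eqref{eq: average}, the sum over $a$ contributes at most $Ck_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{res: one scale}]
Let $\rho=\theta^2/(32C_1)$.
Given $\nu_0$, fix an integer $J>32C_0/\theta^2$, choose the scales as in Lemma~\ref{res: scales}, and let $n_*=n_J$.
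Suppose that $\|\pi(\nu_0)\|\le\rho$ and that the conclusion fails.
As $\mu_{n_\infty}$ is a probability measure, the Cauchy--Schwarz inequality gives
\[
\left(\frac{J\theta}4\right)^2\le\Bigl(\sum_{x\in G}\sum_{j\le J}\chi_j(x)\Bigr)^2\le\sum_{i,j\le J}I_{ij}\le JC_0+J^2C_1\rho<\left(\frac{J\theta}4\right)^2.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: spectral}]
By Theorem~\ref{thm: pure}, the bound $\|\pi(\mu_n)\|\le\theta$ implies $\|\pi(E_{\omega+1/n})\|\le C\theta n$.
If $\theta$ is a small enough constant, Lemma~\ref{res: renewal} then yields $\|\pi(E_{\omega-1/n})\|\le Cn$.
Fix such a $\theta$, and let $\rho$ be given by Proposition~\ref{res: one scale}.
Take for $\nu_0$ a convolution power $\sigma_3^{*k}$ with $(1-\epsilon)^k\le\rho$.
Let $\eta=\min\{\omega,1/n_*\}$.
Then $\|\pi(E_{\omega-\eta})\|\le Cn_*$.
Since $\one_{B(r)}\le e^{(\omega-\eta)r}E_{\omega-\eta}$, the theorem follows from \eqref{eq: lower}.
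\end{proof}

\subsection{Proofs of the theorems}
\label{sec: proofs}

For $Y=H\backslash G$ we have $\#(H\cap B(r))=\#B(r)\,\langle\pi(\sigma_r)\delta_H,\delta_H\rangle$.
So Theorem~\ref{thm: spectral} shows that
\begin{equation}
\label{eq: gap}
\|\pi(\sigma_3)\|\le1-\epsilon\quad\Longrightarrow\quad\omega_H\le\omega-\eta,
\end{equation}
where $\eta>0$ depends only on $\epsilon$.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
If $H$ is not co-amenable, then $\|\pi(\sigma_3)\|<1$, and $\omega_H<\omega$ by \eqref{eq: gap}.
If $H$ is co-amenable, then $\|\pi(\kappa)\|=1$ for every finitely supported probability measure $\kappa$, and $\omega_H=\omega$ by Theorem~\ref{thm: roblin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: gap}]
Assume that $G$ has (FM).
The disjoint union of the sets $H\backslash G$, where $H$ runs over the infinite index subgroups, has no invariant mean.
So the same $\epsilon$ works in \eqref{eq: gap} for all of them.
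Conversely, assume that $Y$ has an invariant mean and no finite orbit.
For every finitely supported probability measure $\kappa$, the operator $\pi(\kappa)$ has norm larger than $1/2$ on some orbit.
By Theorem~\ref{thm: roblin}, the point stabilizers have growth rates arbitrarily close to $\omega$.
\end{proof}

\subsection{Growth tightness}

For $p=2$ the next lemma is known, see \cite{CSU,TD}.

\begin{lemm}
\label{res: inner}
There is no conjugation invariant mean on $G$ that vanishes on finite sets.
\end{lemm}

\begin{proof}
Suppose that $\mathfrak m$ is such a mean.
Let $b_g(y)=v(yg)-v(y)$.
For $z\in S$, the functions $b_{zgz^{-1}}$ and $y\mapsto b_g(yz)$ are at distance at most $2\|w\|_p$ in $\ell^p$.
Let $U_t=\{g:\|b_g\|_p\le t\}$ and $\mathfrak m'(P)=\lim_{t\to\infty}\mathfrak m(P\cap U_t)$.
This finitely additive measure is again conjugation invariant.
Let $\alpha$ be its mass.

Assume that $\alpha=0$.
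The probability measures $\beta_g=|b_g|^p/\|b_g\|_p^p$ satisfy $\beta_{zgz^{-1}}(P)-\beta_g(Pz)\to0$ as $\|b_g\|_p\to\infty$.
Hence $P\mapsto\int\beta_g(P)\,d\mathfrak m(g)$ is a right invariant mean on $G$, which is impossible.

Assume that $\alpha>0$, and let $u(y)=\int v(yg)\,d\mathfrak m'(g)$.
For $z\in S$ we have $u(yz)=\int v(ygz)\,d\mathfrak m'(g)=u(y)$, because $w$ tends to $0$ at infinity.
So $u$ is constant.
But $u-\alpha v$ is the uniform limit of the functions $\int_{U_t}b_g\,d\mathfrak m(g)$, which belong to $\ell^p$.
Thus $v$ has a limit at infinity, contradicting Lemma~\ref{res: function}.
\end{proof}

\begin{theo}
\label{thm: tight}
If $N$ is an infinite normal subgroup of $G$, then the image of $B(r)$ in $G/N$ has exponential growth rate smaller than $\omega$.
\end{theo}

\begin{proof}
Suppose that every element of $N$ has a co-amenable centralizer.
Then $N$ contains either an infinite conjugacy class with an invariant mean, or infinitely many finite classes.
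Both contradict Lemma~\ref{res: inner}.
So by Theorem~\ref{thm: main} there is $f\in N$ whose centralizer $K$ satisfies $\omega_K<\omega$.

Assume that the theorem fails.
The proof of \eqref{eq: lower} applies in $G/N$.
Together with Theorem~\ref{thm: pure}, it gives for $r$ large a set $T\subset B(r)$ of at least $ce^{\omega r}$ elements which are distinct modulo $N$ and satisfy $\ell(x)\geq r/2$.
Consider the map
\[
(x,i)\longmapsto x_ifx_i^{-1}x\in B(r+|f|+5),\qquad x\in T,\quad i<\ell(x).
\]
Its domain has at least $cre^{\omega r}$ elements.
If $(x,i)$ and $(x',j)$ have the same image, then $x=x'$ and $x_i^{-1}x_j\in K$.
The number of such coincidences is at most
\[
2\sum_{i\le j\le r}\#B(i+2)\cdot\#\bigl(K\cap B(j-i+2)\bigr)\cdot\#B(r-j+3)\le C_f\,re^{\omega r}.
\]
By the Cauchy--Schwarz inequality, the image has at least $c_f\,re^{\omega r}$ elements.
For $r$ large this contradicts Theorem~\ref{thm: pure}.
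\end{proof}

\appendix

\section{Co-amenable subgroups have full growth rate}
\label{sec: roblin}

We prove here a uniform version of Roblin's theorem.
As in \cite[Appendix~B]{CDS} we use a random walk with long steps.
Marks serve to recover the steps from their product.

\begin{theo}
\label{thm: roblin}
For every $\epsilon\in(0,1/10)$ there is a finitely supported symmetric probability measure $\kappa$ on $G$ with the following property.
If $H$ is a subgroup and $\|\pi(\kappa)\|>1/2$ on $\ell^2(H\backslash G)$, then $\omega_H\geq(1-11\epsilon)\omega$.
\end{theo}

\begin{proof}
Apply Lemma~\ref{res: junction} with $F=\{1\}$, and let $f=f_-^{-1}f_+$.
Let $n$ be large.
We take for $\kappa$ the law of
\[
\beta=\alpha f^{-1}\gamma f\alpha',
\]
where $\alpha$, $\gamma$, $\alpha'$ are independent with laws $\sigma_{\sqrt n}$, $\sigma_n$, $\sigma_{\sqrt n}$.
It is symmetric and supported on $B(n')$, where $n'=n+2\sqrt n+2|f|\le2n$.
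Since $G$ is not amenable, Theorem~\ref{thm: spectral} shows that $\kappa$ has norm at most $Ce^{-\eta n}$ on $\ell^2(G)$, for some $\eta>0$.

\paragraph{Confining the walk.}
There is a finite set $Q\subset H\backslash G$ such that the compression of $\pi(\kappa)$ to $\ell^2(Q)$ has an eigenvalue $\lambda>1/2$ with a non-negative unit eigenvector $\psi$.
Let $k\geq1$.
Consider sequences made of a point $y_0\in Q$ and $k$ triples $(\alpha_i,\gamma_i,\alpha_i')$, such that all the points $y_i=y_0\beta_1\cdots\beta_i$ lie in $Q$.
We weight such a sequence by $\lambda^{-k}\psi(y_0)\psi(y_k)$ times the probability of the triples under the product law.
As $\kappa$ is symmetric, this is a probability measure, and its marginal on $j$ consecutive steps has the same form.
So any $j$ consecutive triples have density at most $\lambda^{-j}\le2^j$ with respect to the product law.

\paragraph{Recovering one step.}
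Let $X_{i,j}=\gamma_if\alpha_i'\beta_{i+1}\cdots\beta_{i+j}$ and $X_i=X_{i,k-i}$.
Let $y$ be a fixed element, or a function of $\gamma_i$.
Under the product law, given $\gamma_i$ and $\beta_{i+j+1}$, the element $yX_{i,j}$ is a translate of a random element with law $\sigma_{\sqrt n}*\kappa^{*j}$.
This law is bounded by its $\ell^2$-norm, hence by $Ce^{-\omega\sqrt n/2}(Ce^{-\eta n})^j$.
By \eqref{eq: variation} and Jensen's inequality, the confined walk satisfies
\[
\E\,|v(yX_{i,j+1})-v(yX_{i,j})|\le\Delta_j:=2^{j+2}\,Cn\left(e^{-\omega\sqrt n/2}(Ce^{-\eta n})^j\right)^{1/p}.
\]
As $n\to\infty$ we have $\sum_j\Delta_j\to0$.
Moreover there is $j_0$, independent of $n$, such that $\#B(2n)\sum_{j\geq j_0}\Delta_j\to0$.

Let $\Lambda_i=M_{1/2}(X_i)\cap B(2n)$.
We call $i$ \emph{good} if $f_-\gamma_i^{-1}\in\Lambda_i$ and $\#\Lambda_i\le n^{p+1}$.
For $y=f_-\gamma_i^{-1}$ we have $yX_{i,0}=f_+\alpha_i'$.
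So by Lemma~\ref{res: junction} and the bound on $\sum_j\Delta_j$, the first condition fails with probability at most $4\epsilon+o(1)$.
By the choice of $j_0$, with probability $1-o(1)$ the set $\Lambda_i$ is contained in $M_{1/4}(X_{i,j})$, where $j=\min\{j_0,k-i\}$.
By \eqref{eq: marks}, the second condition then holds for $n$ large.
Thus for $n$ large, independently of $k$ and $H$, each index is bad with probability at most $5\epsilon$.
With probability at least $1/2$, at most $10\epsilon k$ indices are bad.

\paragraph{Counting products.}
Fix $x\in G$.
We count the sequences of triples with $\beta_1\cdots\beta_k=x$ and at most $10\epsilon k$ bad indices.
First choose the set of bad indices and all the $\alpha_i$ and $\alpha_i'$.
Then choose the $\gamma_i$ in order.
At step $i$ the element $X_i$ is already known, so there are at most $n^{p+1}$ choices if $i$ is good.
Each sequence has probability at most $2^k\#B(\sqrt n)^{-2k}\#B(n)^{-k}$.
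So all these sequences together have probability at most $\zeta^{-k}$, where
\[
\zeta=\frac{\#B(n)^{1-10\epsilon}}{4n^{p+1}}.
\]
Consequently the product takes at least $\zeta^k/2$ distinct values.
They all lie in $B(kn')$ and send a point of $Q$ into $Q$.
Hence they lie in finitely many sets $t^{-1}Ht'$, which do not depend on $k$.
Letting $k\to\infty$ gives $\omega_H\geq\ln\zeta/n'$.
As $n\to\infty$, this bound tends to $(1-10\epsilon)\omega$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} G. Arzhantseva and I. Lysenok, Growth tightness for word hyperbolic groups, \emph{Math. Z.} 241 (2002).
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.
\bibitem{BV} M. Bekka and A. Valette, Group cohomology, harmonic functions and the first $L^2$-Betti number, \emph{Potential Anal.} 6 (1997).
\bibitem{Bro} R. Brooks, The bottom of the spectrum of a Riemannian covering, \emph{J. Reine Angew. Math.} 357 (1985).
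\bibitem{CSU} I. Chifan, T. Sinclair and B. Udrea, Inner amenability for groups and central sequences in factors, \emph{Ergodic Theory Dynam. Systems} 36 (2016).
\bibitem{Coh} J. M. Cohen, Cogrowth and amenability of discrete groups, \emph{J. Funct. Anal.} 48 (1982).
\bibitem{Coo} M. Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, \emph{Pacific J. Math.} 159 (1993).
\bibitem{Cou} R. Coulon, Patterson--Sullivan theory for groups with a strongly contracting element, arXiv:2206.07361.
\bibitem{CDS} R. Coulon, F. Dal'Bo and A. Sambusetti, Growth gap in hyperbolic groups and amenability, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{CDST} R. Coulon, R. Dougall, B. Schapira and S. Tapie, Twisted Patterson--Sullivan measures and applications to amenability and coverings, arXiv:1809.10881.
\bibitem{DY} L. Ding and W. Yang, Growth gaps and exponential genericity in acylindrically hyperbolic groups, arXiv:2607.25578.
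\bibitem{Ger} V. Gerasimov, Floyd maps for relatively hyperbolic groups, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem{GM} Y. Glasner and N. Monod, Amenable actions, free products and a fixed point property, \emph{Bull. London Math. Soc.} 39 (2007).
\bibitem{Gri} R. Grigorchuk, Symmetrical random walks on discrete groups, in \emph{Multicomponent random systems}, Dekker, 1980.
\bibitem{Kes59} H. Kesten, Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959).
\bibitem{Kes63} H. Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963).
\bibitem{LO} W. L\"uck and D. Osin, Approximating the first $L^2$-Betti number of residually finite groups, \emph{J. Topol. Anal.} 3 (2011).
\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.
\bibitem{OT} D. Osin and A. Thom, Normal generation and $\ell^2$-Betti numbers of groups, \emph{Math. Ann.} 355 (2013).
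\bibitem{Pul} M. Puls, The first $L^p$-cohomology of some groups with one end, \emph{Arch. Math.} 88 (2007).
\bibitem{Rob} T. Roblin, Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative, \emph{Israel J. Math.} 147 (2005).
\bibitem{SY} A. Skenderi and G. Yehuda, Growth gaps and generating sets, arXiv:2608.19101.
\bibitem{Sta} M. Stadlbauer, An extension of Kesten's criterion for amenability to topological Markov chains, \emph{Adv. Math.} 235 (2013).
\bibitem{TD} R. Tucker-Drob, Invariant means and the structure of inner amenable groups, \emph{Duke Math. J.} 169 (2020).
\bibitem{Yan} W. Yang, Statistically convex-cocompact actions of groups with contracting elements, \emph{Int. Math. Res. Not.} (2019).
\end{thebibliography}

\end{document}
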